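\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
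\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Standing water waves in a corner domain]{Standing water waves with surface tension in a corner domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct time-periodic solutions of the two-dimensional capillary-gravity water-waves problem in a bounded container, with free contact points obeying Young's law. The contact angles may take any values in $(0,\pi)$, and no symmetry of the container is assumed. If the liquid at rest has a flat stable surface, every linear sloshing mode gives rise to nonlinear standing waves, for almost every surface tension and for a set of amplitudes of density one at zero. For an arbitrary stable meniscus, any given mode does so for a dense set of bottoms.
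\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An ideal liquid of unit density partly fills a fixed two-dimensional container. It occupies a bounded domain $\Om_t$, whose boundary consists of a free surface $\G_t$ and the wetted part of the wall $\G_w$. These meet at two contact points, at angles $\vartheta_0(t),\vartheta_1(t)$ measured inside the liquid. The velocity $v$ and the pressure $\mathsf P$ solve
\[
\mathrm{(WW)}\qquad\left\{
\begin{array}{ll}
\pa_tv+v\cdot\na v=-\na\mathsf P-g\be,\quad \operatorname{div}v=\operatorname{curl}v=0&\text{in }\Om_t,\\
\mathsf P=\sigma\kappa,\quad \G_t\text{ has normal velocity }v\cdot\bn&\text{on }\G_t,\\
v\cdot\bn=0&\text{on }\G_w,\\
\beta_cv_i=\sigma(\cos\theta_i-\cos\vartheta_i),&i=0,1.
\end{array}\right.
\]
Here $\be$ is the upward unit vector, $\bn$ the outer normal, $\kappa$ the curvature and $\sigma>0$ the surface tension. The last line is the law of Ren and E \cite{RE}, in which $v_i$ is the speed at which a contact point advances, $\theta_i\in(0,\pi)$ is the Young angle and $\beta_c\ge0$ is a friction coefficient.

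This paper is about time-periodic solutions of (WW), that is, about free nonlinear sloshing. The energy decreases at the rate $\beta_c(v_0^2+v_1^2)$, so along a periodic motion both sides of the last equation vanish. We therefore take $\beta_c=0$ throughout. The contact condition becomes Young's law $\vartheta_i(t)=\theta_i$, and the contact points are free to slide.

\subsection{Some known results}
The nonlinear theory of inviscid water waves with contact points has so far been a short-time theory. Ming and Wang proved a priori estimates for (WW) with $\beta_c>0$ in \cite{MW1}, and local well-posedness for angles below $\pi/16$ in \cite{MW2}. They later reached all acute angles \cite{MW3}. Huang, Li and Wang \cite{HLW} treat compressible liquids with acute angles, and de Poyferr\'e \cite{Poy} obtained a priori estimates without surface tension. For viscous liquids, see Guo and Tice \cite{GT}.

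Linear sloshing in general containers is classical; see \cite{KK}, and \cite{LPPS} for the effect of corners on the spectrum when $\sigma=0$. Formal expansions of nonlinear periodic sloshing go back to Moiseev \cite{Moi} and are widely used \cite{FT}. The obstacle to justifying them is a small divisor problem for a quasilinear equation.

This obstacle has been overcome for waves that are periodic in space, over a flat or infinitely deep bottom. Standing gravity waves were constructed by Plotnikov and Toland \cite{PT} and by Iooss, Plotnikov and Toland \cite{IPT}. The work closest to ours is that of Alazard and Baldi \cite{AB}, who constructed capillary-gravity standing waves for almost every surface tension. Quasi-periodic standing waves are due to Berti and Montalto \cite{BM} and to Baldi, Berti, Haus and Montalto \cite{BBHM}. By reflection, these results describe a rectangular tank with contact angles $\pi/2$. Their proofs need high regularity in space and a full pseudodifferential calculus on the circle. At other angles the reflection is lost, and the velocity is in general only H\"older continuous at an obtuse corner. We know of no earlier construction of standing waves with a contact angle other than $\pi/2$.

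\subsection{Main results and ideas}
An \emph{equilibrium} is a Jordan domain $\Om_*$ whose free surface $\G_*$ satisfies $\sigma\kappa+g\,z\cdot\be=\mathrm{const}$ and meets the wall only at its ends, at the angles $\theta_0,\theta_1$. We assume that the wall is smooth near the contact points. Elsewhere it may have finitely many corners, with openings in $(0,\pi)$. We scale so that $\sigma=|\G_*|=1$, which makes $g$ the Bond number, and we parametrize $\G_*$ by arc length, $z_*:[0,1]\to\R^2$.

A normal displacement which preserves the area can be written as $F'$, with $F(0)=F(1)=0$. Let $\psi_F$ be the harmonic function in $\Om_*$ equal to $F$ on $\G_*$ and to $0$ on the wall. The kinetic energy and the second variation of the potential energy are given by the forms
\begin{equation}\label{forms}
\begin{split}
\la\La F,G\ra&=\int_{\Om_*}\na\psi_F\cdot\na\psi_G,\\
\la K_*F,G\ra&=\int_0^1\big(F''G''+(g\,\bn\cdot\be-\kappa^2)F'G'\big)dx+\sum_{i=0,1}\beta_iF'(i)G'(i).
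\end{split}
\end{equation}
Here $\beta_i=-\kappa(i)\cot\theta_i-\kappa_w(i)/\sin\theta_i$, and $\kappa_w$ is the curvature of the wall, positive for a convex container. The equilibrium is \emph{stable} if $K_*$ is positive definite on $H^2\cap H^1_0$. The sloshing frequencies $0<\om_1\le\om_2\le\cdots$ and the modes $e_j$ are then defined by
\[
K_*e_j=\om_j^2\La e_j,\qquad\la\La e_i,e_j\ra=\delta_{ij}.
\]
In a \emph{smooth family} of equilibria $\Om_*(b)$, the Young angles are fixed, $g$ depends smoothly on $b\in\R$, and $\Om_*(b)$ and its wall are carried by a smooth family of diffeomorphisms of the plane.

\begin{theorem}\label{main}
Let $\theta_0,\theta_1\in(0,\pi)$, let $\Om_*(b)$ be a smooth family of equilibria, and let $m\ge1$. Assume that $\Om_*(b_0)$ is stable and that, at $b=b_0$,
\begin{equation}\label{hyp}
\om_j\ne l\om_m\quad\text{for all }j\neq m\text{ and all integers }l\ge1,\qquad\quad\frac{d\om_m}{db}\ne0 .
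\end{equation}
Then there are $\alpha>0$ and an open interval $J\ni b_0$ such that, for almost every $b\in J$, the equilibrium $\Om_*(b)$ has the following property.

\smallskip\noindent
$(\mathrm S_m)$ For each integer $r\ge2$ there is a measurable set $\cE\subset(0,1)$, with $|\cE\cap(0,\eps)|/\eps\to1$ as $\eps\to0$, such that for every $\eps\in\cE$ system {\rm(WW)} with $\beta_c=0$ has a solution of minimal period $2\pi/\om$ and mean kinetic energy $\om^2\eps^2/4$. Its surface has a parametrization $z\in C^r(\R;H^{5/2+\alpha}(0,1))$, even in $t$, its velocity belongs to $C^\alpha(\overline{\Om_t})$, and
\[
\om=\om_m+O(\eps^{1/2}),\qquad (z-z_*)\cdot\bn_*=\eps\,e_m'(x)\cos\om t+O(\eps^{3/2}).
\]
\end{theorem}

The hypothesis \eqref{hyp} disappears in the next two statements.

\begin{corollary}\label{flat}
Take any container and a horizontal segment $\G_*$ which meets its wall at the Young angles $\theta_0,\theta_1\in(0,\pi)$. For almost every Bond number for which this equilibrium is stable, $(\mathrm S_m)$ holds for all $m\ge1$.
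\end{corollary}

\begin{corollary}\label{generic}
Take any stable equilibrium, with any Young angles in $(0,\pi)$. Let $m\ge1$, and let $\Sigma$ be a smooth open arc of the wetted wall, away from the corners and the contact points. There are arbitrarily $C^\infty$-small deformations of the wall, supported in $\Sigma$, for which $(\mathrm S_m)$ holds.
\end{corollary}

\begin{remark}
Corollary \ref{flat} covers, for example, V-shaped, trapezoidal and circular channels. The meniscus in Corollary \ref{generic} need not be a graph or close to flat. We make no claim about pinned contact points, three-dimensional containers or the Cauchy problem.
\end{remark}

The proof is a Newton iteration in which only the regularity in time is high. In space we work once and for all with curvature in $H^{1/2+\alpha}$. This is too little to conjugate the linearized operator to constant coefficients, as is done in \cite{AB}, and we make no attempt to do so.

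We show instead that the linearized operator has \emph{barriers}. In each dyadic range of time frequencies $[N,2N]$ there is a frequency across which it transmits almost nothing. The difficulty comes from transport by the tangential velocity $V$. At the wave number $k=N^{2/3}$ this term has relative size $k^{-1/2}$, while the relative spacing of the sloshing frequencies is only $k^{-1}$. Three observations deal with it.

First, by Young's law the moving domain is the image of $\Om_*$ under a map which is conformal along the surface, corners included. The time-dependent part of the Dirichlet--Neumann operator then has order zero. Second, the time derivative of the transport term is a commutator with a function of $x$, up to an error which is controlled in Hilbert--Schmidt norm. This bounds the total motion of the frequencies of the frozen problem, and so some spectral gap stays open during the whole period. Third, the same commutator identity gains a small power of $k$ each time a frequency window inside the gap is narrowed by $O(\eps k^{1/2})$. Since $\eps$ is small, the gain can be repeated as often as we need.

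Several ingredients come from earlier work. The use of the curvature as a coordinate follows \cite{SZ,MW2}, and the linearization is a form of Lannes's shape derivative formula \cite{Lan}. The normalization of space and time is that of \cite{AB}, and our commutator is an infinitesimal version of the conjugation by an operator of type $(\frac12,\frac12)$ introduced there. Barriers play the role of the separation of singular sites in \cite{CW,Bou}, and are related to the adiabatic theory of systems with growing gaps \cite{How,Nen}. Parameters are excluded by eigenvalue variation, as in \cite{BB}.

\subsection{Organization of the paper}
Section 2 studies $\La$. Section 3 gives coordinates for the surfaces near $\G_*$. Section 4 reduces (WW) to one equation and linearizes it. The barriers are constructed in Section 5, and Section 6 contains the iteration and the proofs of the main results.

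\subsection{Notations}\

\noindent - We identify $\R^2$ with $\mathbb C$. A prime is $\pa_x$, and $\rho(x)=\min(x,1-x)$, $D=-i\pa_x$, $A=|D|$, $D_t=-i\pa_t$, $\T=\R/2\pi\mathbb Z$.

\noindent - $\cH^s$ is the space of odd functions in $H^s(\R/2\mathbb Z)$, with norm $\|F\|_s=\|A^sF\|_{L^2(0,1)}$. Thus $\cH^s=H^s(0,1)$ for $|s|<\frac12$, $\cH^{1/2}=H^{1/2}_{00}(0,1)$, and $\cH^s=\{F\in H^s:F(0)=F(1)=0\}$ for $\frac12<s<\frac52$. Fourier multipliers act on $\R/2\mathbb Z$, where $F'$ is even.

\noindent - $\la\cdot,\cdot\ra$ extends the product of $L^2(0,1)$, and forms are identified with operators. $X'$ is the dual of $X$, and $\HS$ denotes the Hilbert--Schmidt norm.

\noindent - Implicit constants are uniform for $b$ near $b_0$, and never depend on $k$ or $N$.

\section{Some preliminaries}

All the angles of $\Om_*$ are less than $\pi$. Hence $\Delta:W^{2,p}\cap W^{1,p}_0(\Om_*)\to L^p(\Om_*)$ is an isomorphism for $p=2$ and for some $p=p_0\in(2,4)$; see \cite[\S5.2]{Gri}. We fix $0<\alpha<\frac12-\frac1{p_0}$, so that functions in $W^{1,p_0}(\Om_*)$ have traces in $H^{1/2+\alpha}(0,1)$. We use freely that functions in $H^{1/2+\alpha}$ are $C^\alpha$, have summable Fourier coefficients, and are multipliers of $H^s$ for $|s|\le\frac12+\alpha$.

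\begin{lemma}\label{DN}
(1) We have $\|\psi_F\|_{W^{2,p_0}}\lesssim\|F\|_2$, and $\|\psi_F\|_{H^{s+1/2}}\lesssim\|F\|_s$ for $-\frac12\le s\le\frac32$.

(2) The operator $\La:\cH^s\to\cH^{s-1}$ is bounded for $-\frac12<s<\frac32$. There is $\delta\in(0,\alpha/2)$ such that it is invertible for $-\delta\le s\le1+\delta$.
\end{lemma}

\begin{proof}
The first bound and the case $s=\frac32$ follow from the isomorphisms above. If $\chi\in H^2\cap H^1_0(\Om_*)$, then $\int\psi_F\Delta\chi=\int_{\G_*}F\pa_\bn\chi$. Differentiate $\chi$ along a smooth field which is tangent to the wall, transversal to $\G_*$ and supported near $\G_*$. The result is in $H^1$ and vanishes on the wall, so $\|\pa_\bn\chi\|_{1/2}\lesssim\|\Delta\chi\|_{L^2}$. This gives the case $s=-\frac12$, and (1) follows by interpolation. The trace theorem bounds $\La$ for $1<s<\frac32$. Symmetry and interpolation give the other values of $s$.

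Map $\Om_*$ conformally onto $(0,1)\times(-\infty,0)$, sending the contact points to the two corners. Let $x\mapsto y(x)$ be the boundary correspondence on $\G_*$. Near the $i$-th end, $y'\approx\rho^{\pi/(2\theta_i)-1}$ by \cite[Theorem 3.9]{Pom}. If $F=\tilde F\circ y$, then $\La F=y'\,(A\tilde F)\circ y$. Thus $\|\La F\|_0$ and $\|F'\|_0$ are the norms of $A\tilde F$ and $\tilde F'$ in $L^2(\varpi\,dy)$, where $\varpi\approx\rho(y)^{1-2\theta_i/\pi}$. The exponent lies in $(-1,1)$, so $\varpi$ is an $A_2$ weight and the conjugate function operator is bounded on $L^2(\varpi)$ \cite{HMW}. Hence $\La:\cH^1\to\cH^0$ is invertible. An operator which is bounded on a complex interpolation scale and invertible at an interior point is invertible at nearby points \cite{Sn}. Duality and interpolation finish the proof.
\end{proof}

For a large wave number $k$ we define the Hilbert norms
\begin{align*}
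\|F\|_Y^2&=k^2\|F\|_1^2+\|F\|_2^2,&\|F\|_W^2&=k^3\la\La F,F\ra+\la K_*F,F\ra,\\
\|F\|_X^2&=k^4\|F\|_0^2+\|F\|_2^2,&\|F\|_{Z_0}^2&=k^{4+2\delta}\|F\|_{-\delta}^2+\|F\|_2^2 .
\end{align*}
They differ only at frequencies below $k$, and $\|F\|_Y\lesssim\|F\|_W\lesssim\|F\|_X\lesssim\|F\|_{Z_0}$. Also
\begin{equation}\label{scale}
\|F\|_s\lesssim k^{s-2}\|F\|_X\quad(0\le s\le2),\qquad\|F\|_s\lesssim k^{s-2}\|F\|_Y\quad(1\le s\le2).
\end{equation}
Finally we set
\[
P_h=h^3\La-A^4,\qquad\|F\|_Z^2=\|F\|_{Z_0}^2+k^{2\delta}\|P_kF\|_{Y'}^2 .
\]

\begin{lemma}\label{elliptic}
For $F,F_1\in\cH^2$ and $s\in\{0,\delta\}$,
\begin{gather}
k^{2+s}\|F\|_{-s}\lesssim\|F\|_W+\|F_1\|_2+k^{s-1}\big\|\one_{A\le k}(k^3\La F-A^4F_1)\big\|_{-1},\label{low}\\
\|F\|_Z\lesssim k^2\|F\|_0+k^\delta\|P_kF\|_{Y'}.\label{ell}
\end{gather}
\end{lemma}

\begin{proof}
We have $\|F\|_{-s}\lesssim\|\La F\|_{-1-s}$. The frequencies above $k$ contribute $O(k^{-1/2-s}\|F\|_{1/2})$, and $\|\one_{A\le k}A^4F_1\|_{-1-s}\le k^{1-s}\|F_1\|_2$. This proves \eqref{low}. Pairing $P_kF$ with $F$ and interpolating gives $\|F\|_X\lesssim k^2\|F\|_0+\|P_kF\|_{Y'}$. Now use \eqref{low} with $F_1=F$, together with $\|\one_{A\le k}q\|_{-1}\lesssim k\|q\|_{Y'}$.
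\end{proof}

The effect of the corners is contained in the symmetric operator $T=\La-A$.

\begin{lemma}\label{Tlemma}
(1) For $j=0,1$ and $-\frac12\le s\le\frac54$, we have $|\pa_x^jTF(x)|\lesssim\rho(x)^{s-3/2-j}\|F\|_s$.

(2) For $a\in\{0,\alpha\}$ and $1\le k_1\le k$,
\begin{gather*}
\|\rho^aT\|_{\HS(X\to L^2)}\lesssim k^{-1-a},\qquad\|A^{-1}T\|_{\HS(Z_0\to L^2)}\lesssim k^{-2},\\
\|\one_{A\le k_1}A^{-1}T\|_{\HS(Z_0\to L^2)}\lesssim k^{-2}(k_1/k)^\delta .
\end{gather*}

(3) If $|\Theta'|\le\rho^\alpha$, then $\|[T,\Theta]\|_{\HS(\cH^{-\delta}\to L^2)}\lesssim1$.
\end{lemma}

\begin{proof}
(1) The curve $z_*$ solves an analytic ODE, so it extends to a conformal map near $[0,1]$. Subtract from $\psi_F\circ z_*$ the harmonic extension of $F$ to the half-strip. The difference is harmonic in the lower half-disc of center $x$ and radius $c\rho(x)$. It vanishes on the diameter, where its normal derivative is $TF$. Reflect it and use interior estimates. By Lemma \ref{DN}, its $L^2$ norm is $O(\|F\|_{-1/2})$, and the $L^8$ norm of its gradient is $O(\|F\|_{5/4})$, since $H^{3/4}\subset L^8$. These give the two extreme values of $s$, and we interpolate.

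(2) Let $s_n=\sin\pi nx$. By (1), $\sum_{n\sim M}|\pa_x^jTs_n(x)|^2\lesssim\rho^{2s-3-2j}M^{2s}$. Take $s=\frac54$ where $\rho<1/M$ and $s=0$ elsewhere. We obtain
\begin{equation}\label{dyadic}
\sum_{n\sim M}\Big(\|\rho^aTs_n\|_0^2+\|\rho^{1+a}(Ts_n)'\|_0^2\Big)\lesssim M^{2-2a},\qquad|a|<\tfrac14 .
\end{equation}
Dividing by $(k^2+M^2)^2$ and summing over dyadic $M$ gives the first bound. Next, splitting the Gagliardo integral at $|x-y|=\rho(x)/2$ shows that
\begin{equation}\label{whitney}
\|q\|_\delta\lesssim\|\rho^{-\delta}q\|_0+\|\rho^{1-\delta}q'\|_0 .
\end{equation}
So \eqref{dyadic} with $a=-\delta$ and the symmetry of $T$ give $\|\one_{A\sim M}T\|_{\HS(\cH^{-\delta}\to L^2)}\lesssim M^{1+\delta}$. Summation over $M\le k_1$ yields the third bound. The second follows from the first and the third.

(3) Suppose that $|\Theta_0|+\rho|\Theta_0'|\lesssim\rho^{1+\alpha}$. Since $\rho^{\alpha-\delta-1/2}\in L^2$, (1) and \eqref{whitney} show that $\Theta_0T$ is Hilbert--Schmidt from $\cH^{-\delta}$ to $L^2$ and from $L^2$ to $\cH^\delta$. Thus both $\Theta_0T$ and $T\Theta_0$ are Hilbert--Schmidt from $\cH^{-\delta}$ to $L^2$. It remains to treat one smooth $\Theta$ which equals $0$ near $0$ and $1$ near $1$.

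Write $1=\chi_0+\chi_1+\chi_2$, where $\chi_i$ for $i=0,1$ equals $1$ near $i$ and is supported where $\Theta=i$. The terms $\chi_i[T,\Theta]\chi_j$ which contain $\chi_2$ are covered by the previous paragraph, and the terms with $i=j\in\{0,1\}$ vanish. We are left with $\chi_0T\chi_1$ and $\chi_1T\chi_0$, where the supports are disjoint. By Lemma \ref{DN}(1) and local $H^2$ regularity at the corner, these map $\cH^{-1/2}$ to $H^{1/2}$. From $\cH^{-\delta}$ to $L^2$ their singular values are therefore $O(n^{\delta-1})$, which is square summable.
\end{proof}

\section{Definitions of surfaces and domains}

\subsection{The pressure as a coordinate}
A curve $z\in H^{5/2+\alpha}(0,1)$ near $z_*$ is \emph{admissible} if its speed $|z'|=\ell$ is constant, its ends lie on the wall and satisfy Young's law, and it encloses the area $|\Om_*|$. Let $\bt=z'/\ell$ and $\pa_s=\ell^{-1}\pa_x$. The orientation is such that $\bn=i\bt$, and $\bt_s=-\kappa\bn$. To $z$ we associate
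\[
u=\kappa+g\,z\cdot\be\ \in\ \cU:=H^{1/2+\alpha}(0,1)/\R .
\]
We identify $u$ with the functional $G\mapsto\int_0^1uG'dx$. This identifies $\cU$ with $\cH^{\alpha-1/2}$.

Dots will denote variations. For an admissible variation we write
\[
\dot z=\eta\bn+\zeta\bt,\qquad F(x)=\ell\int_0^x\eta .
\]
Then $F\in\cH^2$, because the area is fixed. The tangent turns by $\eta_s-\kappa\zeta$, and
\begin{equation}\label{var}
\zeta_s+\kappa\eta=\dot\ell/\ell,\qquad\dot u=-\eta_{ss}+(g\,\bn\cdot\be-\kappa^2)\eta+\zeta u_s .
\end{equation}
At $x=1$ the wall has direction $\cos\theta_1\bt+\sin\theta_1\bn$. Hence $\zeta=\eta\cot\theta_1$ there, and the wall turns by $\kappa_w\eta/\sin\theta_1$. With the same computation at $x=0$, Young's law gives
\begin{equation}\label{robin}
\eta_s=\beta_0\eta\ \text{ at }x=0,\qquad\eta_s=-\beta_1\eta\ \text{ at }x=1,
\end{equation}
where $\beta_i$ is computed on $z$. At the equilibrium, \eqref{var} and \eqref{robin} say that $\dot u=K_*F$.

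\begin{lemma}\label{coord}
If $\Om_*$ is stable, every small $u\in\cU$ comes from a unique admissible curve near $z_*$. This curve depends smoothly on $(b,u)$ in $H^{5/2+\alpha}$.
\end{lemma}

\begin{proof}
Fix a representative of $u$, a point of the wall near $z_*(0)$, and numbers $\ell,c$. Start from that point at the Young angle and solve the ODE $\kappa+g\,z\cdot\be=u+c$ with speed $\ell$. The solution is smooth in the data. The three free parameters must satisfy three equations, for the position of the right end, the angle there and the area. An element of the kernel of their Jacobian at the equilibrium gives a variation with $K_*F=0$, so $\eta=0$. Then $\zeta_s$ is constant and $\zeta$ vanishes at both ends, so $\zeta=\dot\ell=\dot c=0$. The implicit function theorem applies.
\end{proof}

We write $S_u\dot u=F$. The map $u\mapsto S_u$ is smooth with values in the bounded operators from $\cU$ to $\cH^2$.

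\subsection{The moving domain}
Let $\Om_u$ be the domain bounded by this curve. Define $\psi^u_F$ and $\La_u$ as in \eqref{forms}, with $\psi_F^u\circ z=F$, and set $R_u=\La_u-\La$.

\begin{lemma}\label{Rlemma}
For small $u$ the following hold.

(1) The maps $F\mapsto\na\psi_F^u\circ z$ and $\La_u$ are bounded from $\cH^2$ to $H^{1/2+\alpha}(0,1)$, and smooth in $(b,u)$.

(2) For $|s|\le\frac12$, both $R_u$ and $\pa_b\La$ are bounded on $\cH^s$, and smooth in $(b,u)$.

(3) For Lipschitz $\Theta$, we have $\|[R_u,\Theta]\|_{\cH^{-1/2}\to\cH^{1/2}}\lesssim\|\Theta\|_{W^{1,\infty}}$.
\end{lemma}

\begin{proof}
Choose smooth coordinates $(x,y)\in[0,1]\times(-y_0,y_0)$ near $\G_*$, in which $z_*(x)=(x,0)$, the liquid is $\{y<0\}$ and the wall is $\{x=0,1\}$. Let $z=(\xi_1,\xi_2)$ in these coordinates, and let $\chi(y)$ be a cutoff equal to $1$ near $0$. The map $(x,y)+\chi(y)(\xi_1-x,\xi_2)$, extended by the identity, is a $C^2$ diffeomorphism from $\Om_*$ to $\Om_u$ which depends smoothly on $u$. The pulled-back Laplacian is a small perturbation of $\Delta:W^{2,p_0}\to L^{p_0}$. This proves (1), and shows that the pull-back of $\psi_F^u$ is smooth in $u$ with values in $W^{2,p_0}$.

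For (2) and (3) we use another diffeomorphism,
\[
\Xi(x,y)=(x,y)+\chi(y)\big(\xi_1(x)-x+y\gamma_1(x),\ \xi_2(x)+y\gamma_2(x)\big).
\]
Choose $\gamma_1,\gamma_2\in H^{3/2+\alpha}\subset C^1$ so that, in the physical plane, the differential of $\Xi$ at $z_*(x)$ is multiplication by the complex number $z'(x)/z_*'(x)$. By Young's law this similarity sends the direction of the wall at $z_*(i)$ to its direction at $z(i)$. Hence $\gamma_1(0)=\gamma_1(1)=0$, and $\Xi$ maps $\Om_*$ onto $\Om_u$. The Dirichlet integral pulls back to $\int a_u\na\psi\cdot\na\psi$, where $a_u=I$ on $\G_*$ and $a_u$ is Lipschitz in $y$. So, with $\fd=\operatorname{dist}(\cdot,\G_*)$, the quotient $(a_u-I)/\fd$ is a smooth $L^\infty$-valued function of $u$ which vanishes at $u=0$.

Write $\psi^u_F$ also for its pull-back. Testing the equation of $\psi_F$ with $\fd^2\psi_F$ gives $\|\fd\na\psi_F\|_{L^2}\lesssim\|\psi_F\|_{L^2}\lesssim\|F\|_{-1/2}$. The identity
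\[
\la R_uF,G\ra=\int_{\Om_*}(a_u-I)\na\psi_F^u\cdot\na\psi_G
\]
then bounds $R_u$ on $\cH^{1/2}$, smoothly in $u$. Symmetry and interpolation give the other values of $s$. The Young angles do not depend on $b$, so the same construction works with $\Om_*(b_0)$ as reference domain for all nearby $b$. This gives the statements about $b$.

To prove (3), extend $\Theta$ to a Lipschitz function on $\Om_*$. Then
\[
\la[\La_u,\Theta]F,G\ra=\int_{\Om_*}a_u\na\Theta\cdot\big(\psi^u_F\na\psi_G^u-\psi_G^u\na\psi_F^u\big).
\]
The function $\psi^\sharp_F=\psi_F^u-\psi_F\in H^1_0$ satisfies $\|\psi^\sharp_F/\fd\|_{L^2}\lesssim\|\na\psi^\sharp_F\|_{L^2}\lesssim\|\fd\na\psi_F\|_{L^2}$, by Hardy's inequality and the energy estimate. Subtract the identity for $u=0$. Every remaining term contains $a_u-I$ or a function $\psi^\sharp$, and is therefore $O(\|\na\Theta\|_\infty\|F\|_{-1/2}\|G\|_{-1/2})$.
\end{proof}

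\section{Equivalent formulation of the problem}

\subsection{The equation for $u$}
Rescale time so that the period is $2\pi$, and set $\lambda=\om^2$. Let $u\in C^2(\T;\cU)$ be small. The function $w=S_uu_t$ satisfies $w'=\ell\,z_t\cdot\bn$. Hence
\[
v=i\na\psi^u_w=\na\phi
\]
is the irrotational incompressible field which satisfies the kinematic conditions. We also write $v$ for the trace $v\circ z$. The trace $\Phi=\phi\circ z$ satisfies $\Phi'=v\cdot z'=-\La_uw$. On the surface, $\phi_t+\frac12|v|^2$ equals
\[
\cI(u):=\Phi_t-z_t\cdot v+\tfrac12|v|^2 .
\]
By Lemma \ref{Rlemma}(1), $\cI(u)(t)\in\cU$ is a smooth function of $(b,u,u_t,u_{tt})(t)$, and $\cI(0)=0$. Bernoulli's law takes the form
\begin{equation}\label{eq}
\cF(\lambda,u):=u+\lambda\,\cI(u)=0 .
\end{equation}
The map $\cF$ preserves evenness in $t$. We also set $\cT(u)=\frac12\int_\T\la\La_uw,w\ra dt$.

The field $v-z_t$ is tangent to the surface, so we may define
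\[
v-z_t=Vz',\qquad\cD=\pa_t+V\pa_x .
\]
At a contact point $v-z_t$ is tangent to the wall as well, and so it vanishes. Thus $V\in\cH^{1/2+\alpha}$.

\subsection{Linearization}

\begin{lemma}\label{lin}
Let $\dot u\in C^2(\T;\cU)$ and $F=S_u\dot u$. Then
\begin{equation}\label{linear}
\dd_u\cF\,\dot u=-\cL F+\zeta\cF_s,\qquad\dd\cT\,\dot u=-\int_\T\la\cI,F\ra dt,
\end{equation}
where $\zeta\cF_s$ is the functional $G\mapsto\la\cF_s,\zeta G'\ra$, and $\cL$ is the symmetric operator
\begin{gather*}
\cL=\lambda\,\cD^*\La_u\cD-\ell^{-3}K_u,\\
\la K_uF,G\ra=\int_0^1F''G''dx+\la\fa,F'G'\ra+\ell\sum_i\beta_iF'(i)G'(i),\qquad\fa=\ell^2\big((\lambda\cD v+g\be)\cdot\bn-\kappa^2\big).
\end{gather*}
\end{lemma}

The coefficient $\fa$ belongs to $H^{\alpha-1/2}(0,1)$. By the product rule in Sobolev spaces,
\begin{equation}\label{abound}
|\la\fa,F'G'\ra|\lesssim\|\fa\|_{H^{\alpha-1/2}}\|F\|_{3/2}\|G\|_{3/2},\qquad|F'(i)|^2\lesssim\|F\|_1\|F\|_2 .
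\end{equation}
In the same way $\|\zeta\cF_s\|_{-2}\lesssim\|\dot u\|_\cU\|\cF\|_\cU$.

\begin{proof}
Let $\phi^\circ,\psi^\circ$ be the variations of $\phi$ and $\psi=\psi_w^u$ at a fixed point of the plane. By the proof of Lemma \ref{Rlemma}(1), they are conjugate harmonic functions in $W^{1,p_0}$, and $\psi^\circ=0$ on the wall. From $w'=\operatorname{Im}(\overline{z'}z_t)$ and $F'=\operatorname{Im}(\overline{z'}\dot z)$ we get $(\dot w-F_t)'=\operatorname{Im}(\overline{\dot z}z_t)'$. At $x=0$ the vectors $\dot z$ and $z_t$ are parallel, so $\dot w=F_t+\operatorname{Im}(\overline{\dot z}z_t)$. Therefore, on the surface,
\[
\psi^\circ=\dot w-\operatorname{Im}(\overline{\dot z}v)=\cD F,\qquad\phi^\circ=\dot\Phi-v\cdot\dot z,\qquad(\phi^\circ)'=-\La_u\cD F .
\]
Using $\Phi'=v\cdot z'$ and its variation, we find the following identities in $H^{\alpha-1/2}(0,1)$:
\[
\dot\cI=\cD\dot\Phi-v\cdot\cD\dot z=\cD\phi^\circ+\dot z\cdot\cD v,\qquad\cI_s=\bt\cdot\cD v .
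\]
Together with \eqref{var}, they give
\[
\dot\cF=-\eta_{ss}+\ell^{-2}\fa\eta+\lambda\cD\phi^\circ+\zeta\cF_s .
\]
Multiply by $G'$, with $G(t)\in\cH^2$, and integrate in $(t,x)$. By \eqref{robin}, the first two terms give $\int\ell^{-3}\la K_uF,G\ra dt$. Also $\iint\cD\phi^\circ\,G'=\int\la(\phi^\circ)',\cD G\ra dt=-\int\la\La_u\cD F,\cD G\ra dt$. This is the first formula. The variation of the kinetic energy is $-\int\Phi'\,\cD F\,dx+\frac12\int|v|^2F'dx$. Since $\iint\Phi'F_t=\iint\Phi_tF'$ and $V\Phi'=v\cdot(v-z_t)$, the second formula follows.
\end{proof}

We shall need to recover $\dot u$ from $F$ without losing regularity in space. Write $-\cL=\cK+\cM$, where
\begin{align*}
\cK F&=\ell^{-3}K_uF+\lambda\,\pa_t(\La_uV)\,F'+\lambda\big(V\La_u(VF')\big)',\\
\cM F&=\lambda\Big(\La_uF_{tt}+(\pa_t\La_u)F_t+\La_u(VF_t')+(V\La_uF_t)'\Big).
\end{align*}

\begin{lemma}\label{static}
Let $u$ be small in $C^2(\T;\cU)$. Then $\cK(t):\cH^2\to\cH^{-2}$ is invertible, and $\cM$ is bounded from $C^2(\T;\cH^2)$ to $C(\T;\cU)$. Moreover
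\begin{equation}\label{N}
\dd_u\cF\,\dot u=\cN\dot u+\cM S_u\dot u,\qquad\cN\dot u=\cK S_u\dot u+\zeta\cF_s,
\end{equation}
where $\cN(t)$ is an invertible operator on $\cU$ which depends smoothly on $(b,\lambda,u,u_t,u_{tt})(t)$.
\end{lemma}

\begin{proof}
The operator $\cK$ is close to $K_*$. The bound on $\cM$ follows from Lemmas \ref{DN} and \ref{Rlemma}, the last term being handled by Lemma \ref{Rlemma}(1). Formula \eqref{N} restates \eqref{linear}, and its second half shows that $\cN$ contains no time derivative of $\dot u$. We may therefore compute $\cN(t)$ from the first half, with $\dot u$ independent of $t$. This shows that it is bounded on $\cU$, smooth in its arguments, and equal to the identity when $u=0$.
\end{proof}

\section{The linear problem on the free surface}

In this section $r\ge3$ is an integer, $\om$ stays near $\om_m$, and $\eps$ is a bound for $\|u\|_{C^{r+2}(\T;\cU)}$. We introduce a new time $\tilde t$ and a new velocity by
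\begin{equation}\label{time}
d\tilde t=\om^{-1}\ell^{-3/2}dt,\qquad\tilde t(0)=0,\qquad\tilde V=\om\ell^{3/2}V .
\end{equation}
The tildes are dropped until the end of the section. The period is now close to $2\pi/\om$, and $L=\ell^3\cL$ becomes
\[
L=\ell^{3/2}(D_t+DV)\,\ell^{-3/2}\La_u\,(D_t+VD)-K_u .
\]
The aim of the section is the following result.

\begin{proposition}[Barriers]\label{barrier}
There is an absolute constant $C$ with the following property. Let $\eps$ be small and $N$ large, in terms of $r$. Then there is $\tau_*\in[N,2N]$ such that every real periodic $F\in H^2_t\cH^2$ satisfies
\[
\big\|[L,\one_{|D_t|\le\tau_*}]F\big\|_{L^2\cH^{-2}}\le N^C\nu,\qquad\nu:=N^{-r/3}\|F\|_{H^2\cH^2}+\big\|\one_{N/2\le|D_t|\le3N}LF\big\|_{L^2\cH^{-2}} .
\]
\end{proposition}

\subsection{The size of the terms}
Let $k\approx N^{2/3}$ and $\tau\approx N$. We define
\begin{gather*}
B_V=\La VD+DV\La,\qquad P^0(V,\tau)=\tau^2\La+\tau B_V-K_*,\\
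P(t,\tau)=(\tau+DV)\La_u(\tau+VD)-K_u .
\end{gather*}
Both $L$ and its adjoint $L^*=\ell^{-3/2}L\ell^{3/2}$ have the form $P(t,D_t)+Q_1(t)D_t+Q_0(t)$, with the powers of $D_t$ placed on the right. From \eqref{scale}, \eqref{abound} and Lemmas \ref{DN} and \ref{Rlemma} we read off
\begin{equation}\label{sizes}
\begin{gathered}
\|\La_u\|_{X\to Y'}+\|Q_1\|_{X\to Y'}\lesssim k^{-3},\qquad\|\La_uVD\|_{Y\to Y'}+\|B_V\|_{Y\to Y'}+\|Q_0\|_{X\to Y'}\lesssim k^{-2},\\
\|R_u\|_{X\to X'}\lesssim\eps k^{-4},\qquad\|R_u\|_{Z_0\to Y'}\lesssim\eps k^{-3-\delta},\qquad\|R_uVD\|_{X\to X'}\lesssim\eps k^{-3},\\
\|DV\La_uVD\|_{Y\to Y'}+\|K_u-K_*\|_{Y\to Y'}\lesssim\eps k^{-1},\qquad\|K_*-A^4\|_{Y\to Y'}\lesssim k^{-1}.
\end{gathered}
\end{equation}
The first two time derivatives of these operators obey the same bounds. In particular
\begin{equation}\label{P0}
\big\|\pa_t^j\big(P(t,\tau)-P^0(V(t),\tau)\big)\big\|_{X\to X'}\lesssim\eps/k,\qquad j=0,1,2 .
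\end{equation}

\subsection{A commutator identity}
Let $f\in\cH^{1/2+\alpha}$ be real, with norm at most $1$. For $h\in[k,2k]$ we put
\[
f^\flat=\one_{A\le k}f,\qquad\Theta(x)=\frac23\int_0^xf^\flat,\qquad C_h=i[P_h,\Theta]+hB_f .
\]
The operator $C_h$ is symmetric. Each of its two terms has size $k^{-1}$ from $X$ to $X'$. We show that they cancel on functions for which $P_hF$ is small.

\begin{lemma}\label{comm}
(1) There is an operator $\mathcal G$ from $Z_0$ to a Hilbert space, independent of $h$, such that
\[
\|C_hF\|_{X'}\lesssim k^{-1}\|P_hF\|_{Y'}+\|\mathcal GF\|,\qquad\|\mathcal G\|_\HS\lesssim k^{-1}.
\]
(2) With $\delta_1=\alpha\delta/4$, we have $\|C_kF\|_{X'}\lesssim k^{-1-\delta_1}\|F\|_Z$.

\noindent(3) The commutator $[\La_u,\Theta]$ is bounded on $\cH^0$ and $\cH^{-\delta}$. From $X$ to $X'$,
\[
[\La_uVD,\Theta]=O(k^{-3}),\qquad[DV\La_uVD,\Theta]=O(k^{-2}),\qquad[K_u-A^4,\Theta]=O(k^{-3/2}).
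\]
These bounds also hold with $\La,K_*$ in place of $\La_u,K_u$, and with $f$ in place of $V$.

\noindent(4) For $\mu\in\R$, the norm of $e^{i\mu\Theta}$ is $O(\la\mu/k\ra^2)$ on $X$ and $O(\la\mu\ra^C)$ on $Z$.
\end{lemma}

\begin{proof}
We first replace $\La$ by $A$ and $f$ by $f^\flat$. Define $E_1,E_2,E_3$ by
\begin{gather*}
Af^\flat D+Df^\flat A=2f^\flat AD+E_1,\\
i[A,\Theta]=\tfrac23f^\flat\operatorname{sgn}D+E_2,\qquad i[A^4,\Theta]=\tfrac83f^\flat D^3+E_3 .
\end{gather*}
Their Fourier matrix entries from frequency $n$ to frequency $n+j$ vanish for $|j|>k$. Up to a constant, they are bounded respectively by
\[
|\hat f(j)|\,|j|\,|n|,\qquad|\hat f(j)|\,\one_{|n|\le|j|},\qquad|\hat f(j)|\,|j|\,(k^2+n^2).
\]
Sum the squares with the weights of $Z_0$ and $X'$, using $\sum|j|^{1+2\alpha}|\hat f(j)|^2\lesssim1$. We find that $kE_1$, $k^3E_2$ and $E_3$ have $\HS(Z_0\to X')$ norm $O(k^{-1-\delta})$.

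The main terms add up to $f^\flat$ times the multiplier with symbol
\[
\operatorname{sgn}n\,\Big(2hn^2+\tfrac23h^3-\tfrac83|n|^3\Big)=\fm_h(n)\,(h^3|n|-n^4),\qquad\fm_h(n)=\frac2{3n}\,\frac{h^2+h|n|+4n^2}{h^2+h|n|+n^2}.
\]
Since $h^3A-A^4=P_h-h^3T$, we arrive at
\begin{equation}\label{Cdec}
\begin{split}
C_h={}&f^\flat\fm_h(D)P_h-h^3f^\flat\fm_h(D)T\\
&+\Big\{hE_1+h^3E_2-E_3+h(Tf^\flat D+Df^\flat T)+ih^3[T,\Theta]+hB_{f-f^\flat}\Big\}.
\end{split}
\end{equation}
Each term in braces is a power of $h$ times a fixed operator, and has $\HS(Z_0\to X')$ norm $O(k^{-1-\delta})$. For the terms with $T$ this follows from Lemma \ref{Tlemma}(2),(3) and $|f^\flat|\lesssim\rho^\alpha$. For the last term we use $\|\La\|_{X\to L^2}\lesssim k^{-1}$ and
\[
\|(f-f^\flat)D\|_{\HS(X\to L^2)}\lesssim k^{-1/2}\|f-f^\flat\|_0\lesssim k^{-1-\alpha}.
\]
Multiplication by $f^\flat$ is bounded on $X'$, and $|\fm_h(n)|\lesssim1/|n|$. Hence the first term of \eqref{Cdec}, applied to $F$, is $O(k^{-1}\|P_hF\|_{Y'})$ in $X'$. The second is $O(k\|A^{-1}TF\|_0)$. By Lemma \ref{Tlemma}(2), this proves (1).

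For (2), only the second term of \eqref{Cdec} needs a better bound. Split $\fm_k=\fm^-+\fm^+$ smoothly at the frequency $k_1=k^{1-\alpha/4}$. Lemma \ref{Tlemma}(2) gives the gain $(k_1/k)^\delta=k^{-\delta_1}$ for $\fm^-$. For the other part,
\[
\big\|[f^\flat,\fm^+(D)]\big\|_{L^2\to L^2}\lesssim k_1^{-1}\sum_j|\hat f(j)|\min(1,|j|/k_1)\lesssim k_1^{-1-\alpha}.
\]
Therefore $\|f^\flat\fm^+(D)T\|_{X\to L^2}\lesssim k_1^{-1}k^{-1-\alpha}+k_1^{-1-\alpha}k^{-1}\lesssim k^{-2-\alpha/2}$, and (2) follows.

The entries of $[A,\Theta]$ are $O(|\hat f(j)|)$, and $\sum|j|^\delta|\hat f(j)|\lesssim1$. With Lemmas \ref{Tlemma}(3) and \ref{Rlemma}(3), this bounds $[\La_u,\Theta]$. The next two bounds in (3) follow from Leibniz's rule and \eqref{scale}. In $[K_u-A^4,\Theta]$ the boundary terms cancel, since $F(i)=G(i)=0$. What remains is $\la\fa,\Theta'(FG'-F'G)\ra=O(\|F\|_1\|G\|_{3/2}+\|F\|_{3/2}\|G\|_1)$.

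Finally, $\|\Theta'\|_\infty\lesssim1$ and $\|\Theta''\|_\infty\lesssim k$. This gives the bound for $e^{i\mu\Theta}$ on $X$, and polynomial bounds on $Y$ and $Z_0$. From $\|\Theta''\|_0\lesssim k^{1/2}$ we get $\|[A^4,\Theta]\|_{X\to Y'}\lesssim k^{-1/2}$. With (3), this yields $\|[P_k,\Theta]\|_{Z_0\to Y'}\lesssim k^{-\delta}$. The bound on $Z$ now follows from $[P_k,e^{i\mu\Theta}]=i\int_0^\mu e^{i(\mu-\mu')\Theta}[P_k,\Theta]e^{i\mu'\Theta}d\mu'$.
\end{proof}

\subsection{A gap which stays open}

\begin{lemma}\label{gap}
Let $\eps$ be small and $N=k^{3/2}$ large. There is $\tau_*\in[N,2N]$ such that
\[
\|P^0(V(t),\tau_*)^{-1}\|_{X'\to X}\lesssim k\qquad\text{for all }t .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1. The frozen frequencies.}
Give $\cH^2\times\cH^{1/2}$ the product $\la K_*F_1,G_1\ra+\la\La F_2,G_2\ra$. The form
\[
\la B_{V(t)}F_1,G_1\ra+\la\La F_2,G_1\ra+\la\La F_1,G_2\ra
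\]
defines a compact self-adjoint operator which is $C^1$ in $t$. Let $1/\tau_1(t)\ge1/\tau_2(t)\ge\cdots$ be its positive eigenvalues. Its orthonormal eigenvectors have the form $(\mathsf e_j,\tau_j\mathsf e_j)$ with $P^0(V,\tau_j)\mathsf e_j=0$, and the $\tau_j$ are exactly the positive $\tau$ for which $P^0(V,\tau)$ has a kernel.

Completing the square in $F_2$ shows that the form minus $\tau^{-1}\|(F_1,F_2)\|^2$ is at most $\tau^{-1}\la P^0(V,\tau)F_1,F_1\ra$. For $\tau\approx N$ this is negative when $F_1\neq0$ has only frequencies above $Ck$. By the min-max principle, $\tau_j(t)\le2N$ can occur only for $j\lesssim k$.

The functions $1/\tau_j$ are Lipschitz. For almost every $t$, first order perturbation theory gives
\[
\pa_t\tau_j=-\tau_j^2\la B_f\mathsf e_j,\mathsf e_j\ra,\qquad f=V_t(t),
\]
for a suitable choice of orthonormal eigenvectors. Below, sums run over the $j$ with $\tau_j(t)\in[N,2N]$.

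\textbf{Step 2. Their total motion.}
We claim that
\begin{equation}\label{bessel}
\Big\|\sum c_j\mathsf e_j\Big\|_{Z_0}\lesssim\Big(\sum|c_j|^2\Big)^{1/2}.
\end{equation}
In the norm $W$ this follows from orthonormality, used with the coefficients $c_j$ and $c_j/\tau_j$. If $F=\sum c_j\mathsf e_j$, the eigenvalue equations give $k^3\La F=K_*F_1-k^{3/2}B_VF_2$, where $F_1,F_2$ are sums of the same kind with comparable coefficients. By \eqref{sizes}, $k^3\La F-A^4F_1$ is $O(k^{-1/2}|c|)$ in $Y'$. Now \eqref{low} proves \eqref{bessel}.

Let $h=\tau_j^{2/3}$. By \eqref{sizes}, $\|P_h\mathsf e_j\|_{Y'}\lesssim k^{-1/2}$. Since $\mathsf e_j$ is in the kernel of the symmetric operator $P^0(V,\tau_j)$, we have $\la[P^0(V,\tau_j),\Theta]\mathsf e_j,\mathsf e_j\ra=0$. Apply Lemma \ref{comm}(1),(3) to $f$, whose norm is $O(\eps)$. We get
\[
h\,|\la B_f\mathsf e_j,\mathsf e_j\ra|\lesssim|\la C_h\mathsf e_j,\mathsf e_j\ra|+\eps k^{-3/2}\lesssim\eps\big(k^{-3/2}+\|\mathcal G\mathsf e_j\|\big).
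\]
By \eqref{bessel}, $\sum\|\mathcal G\mathsf e_j\|^2\lesssim k^{-2}$. There are $O(k)$ terms, so the Cauchy--Schwarz inequality gives
\[
\sum|\pa_t\tau_j|\lesssim k^2\cdot\eps k^{-1/2}=\eps N .
\]
Integrate over a period. The part of $[N,2N]$ swept by the $\tau_j(t)$ is a union of $O(k)$ intervals, of total length $O(\eps N)$. For small $\eps$, its complement contains an interval of length $2cN/k=2ck^{1/2}$. Let $\tau_*$ be the midpoint.

\textbf{Step 3. The resolvent.}
Regard $\tau^{-1}P^0(V,\tau)=\tau\La+B_V-\tau^{-1}K_*$ as a self-adjoint operator on $W$. It is $-\tau^{-1}$ plus a compact operator, and its $\tau$-derivative is at least $c'N^{-2}$. None of its eigenvalues vanishes for $|\tau-\tau_*|<ck^{1/2}$. At $\tau_*$ they are therefore at distance $\gtrsim k^{1/2}N^{-2}$ from zero. In other words, $P^0=P^0(V,\tau_*)$ satisfies $\|(P^0)^{-1}\|_{W'\to W}\lesssim k$.

By \eqref{low} with $s=0$, \eqref{sizes} and $\|\one_{A\le k}q\|_{-1}\lesssim k^2\|q\|_{X'}$, we have
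\[
\|F\|_X\lesssim\|F\|_W+k\|P^0F\|_{X'} .
\]
Hence the inverse is $O(k)$ from $W'$ to $X$. By duality it is $O(k)$ from $X'$ to $W$. Using the last inequality again, it is $O(k)$ from $X'$ to $X$.
\end{proof}

\subsection{Proof of Proposition \ref{barrier}}
Take $\tau_*$ from Lemma \ref{gap}, and from now on let $k=\tau_*^{2/3}$. Write $\Pi_\varrho=\one_{|D_t-\tau_*|\le\varrho}$. Two small constants $c_0,\gamma>0$, independent of $r$, are chosen below. We set
\[
n=\lceil2r/\gamma\rceil,\qquad d=\frac{c_0k^{1/2}}{4n+4},
\]
and consider $\varrho$ with $d\le\varrho\le c_0k^{1/2}-3d$. The coefficients of $L$ are $C^r$ in $t$, as operators from $\cH^2$ to $\cH^{-2}$. So the part of $L$ which shifts the time frequency by at least $d$ contributes $O(d^{1-r}\|F\|_{H^2\cH^2})=O(N^C\nu)$. We use this without further comment.

\textbf{Step 1. Control by the $L^2$ norm.}
If $H$ has its time spectrum within $c_0k^{1/2}$ of $\tau_*$, then \eqref{sizes} gives
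\[
\|(L-P_k)H\|_{L^2Y'}\lesssim(\eps k^{-\delta}+k^{-1/2})\|H\|_{L^2Z_0}.
\]
Inserting this in \eqref{ell} and absorbing, we get $\|H\|_{L^2Z}\lesssim k^2\|H\|_{L^2\cH^0}+k^\delta\|LH\|_{L^2Y'}$.

Take $H=\chi(D_t)F$, where $\chi$ is smooth on the scale $d$, equals $1$ within $\varrho$ of $\tau_*$ and is supported within $\varrho+d$. Write $L=\sum_{j\le2}a_j(t)D_t^j$. By \eqref{sizes}, $\sum N^j\|\pa_ta_j\|_{Z_0\to Y'}\lesssim k^{-\delta}$, and $[a_j,\chi(D_t)]=O(d^{-1}\sup\|\pa_ta_j\|)$. Hence
\begin{equation}\label{step1}
\|\Pi_\varrho F\|_{L^2Z}\lesssim k^2\|\Pi_{\varrho+d}F\|_{L^2\cH^0}+d^{-1}\|\Pi_{\varrho+2d}F\|_{L^2Z}+N^C\nu .
\end{equation}

\textbf{Step 2. A wave packet.}
Fix $t_0$, a frequency $\tau$ with $|\tau-\tau_*|\le\varrho+d$, and $q\in L^2(0,1)$. Let $\Theta$ be associated with $f=V_t(t_0)$ as in Lemma \ref{comm}. If $\eps$ is small in terms of $n$, then $k^{1/2}|\Theta|\le d/4$. Put
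\[
\mu=k^{1/2}(t-t_0),\qquad\tilde P(t)=P\big(t,\tau+k^{1/2}\Theta\big),
\]
where the powers of the function $\tau+k^{1/2}\Theta$ are placed on the right. By \eqref{sizes} and \eqref{P0}, $\tilde P(t_0)$ differs from $P^0(V(t_0),\tau_*)$ by $O((c_0+\eps)/k)$ from $X$ to $X'$. We choose $c_0$ so small that Lemma \ref{gap} applies to it. Then
\[
G_0=\tilde P(t_0)^{-1}q\qquad\text{satisfies}\qquad\|G_0\|_X\lesssim k\|q\|_{X'}\le k^{-1}\|q\|_0 .
\]
Taylor's formula, \eqref{P0} and Lemma \ref{comm}(3) give, with remainders from $X$ to $X'$,
\begin{gather*}
\tilde P(t)=\tilde P(t_0)+\mu kB_f+O(\la\mu\ra^2k^{-3/2}),\qquad k[B_f,\Theta]=O(k^{-2}),\\
i[\tilde P(t_0),\Theta]+kB_f=C_k+ik^3[R_u,\Theta]+O(k^{-3/2}).
\end{gather*}
By Lemmas \ref{comm}(2) and \ref{Rlemma}(3), the last line is $O(k^{-1-\delta_1})$ as a form on $Z\times X$. Now differentiate $e^{-i\mu\Theta}(\tilde P(t_0)+\mu kB_f)e^{i\mu\Theta}$ in $\mu$, integrate back, and use Lemma \ref{comm}(4). For every $H$ we obtain
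\begin{equation}\label{conj}
\big|\big\la H,\ \tilde P(t)e^{i\mu\Theta}G_0-e^{i\mu\Theta}q\big\ra\big|\lesssim\la\mu\ra^{C_1}k^{-2-\delta_1}\|H\|_Z\|q\|_0,
\end{equation}
with an absolute constant $C_1$. We fix $\gamma=\delta_1/(C_1+1)$ and $t_1=k^{\gamma-1/2}$.

Let $\varphi\ne0$ be a real Schwartz function whose Fourier transform is supported in $[-1,1]$. Define on $\R$
\[
G(t)=\varphi\Big(\frac{t-t_0}{t_1}\Big)\,e^{i\tau(t-t_0)}e^{i\mu\Theta}G_0 .
\]
For each $x$, the time spectrum of $G$ lies within $\varrho+2d$ of $\tau_*$. So $F_1=\Pi_{\varrho+3d}F$ satisfies
\[
\Big|\int_\R\la F_1,L^*G\ra dt\Big|=\Big|\int_\R\la LF_1,G\ra dt\Big|\lesssim N^C\nu\|q\|_0 .
\]
When $D_t$ falls on the exponentials in $G$, it produces the factor $\tau+k^{1/2}\Theta$. Thus $L^*G$ equals $\varphi\,e^{i\tau(t-t_0)}\tilde P(t)e^{i\mu\Theta}G_0$, plus terms which contain $Q_0$, $Q_1$ or a derivative of $\varphi$. In $X'$ these terms are $O(k^{-3/2}t_1^{-1}\|G_0\|_X)=O(k^{-2-\gamma}\|q\|_0)$, times a rapidly decreasing function of $(t-t_0)/t_1$. Since $\la\mu\ra\lesssim k^\gamma\la(t-t_0)/t_1\ra$, the error in \eqref{conj} has the same size.

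\textbf{Step 3. The gain.}
Introduce the windowed Fourier transform and a local average,
\begin{align*}
\widehat F(t_0,\tau,x)&=\frac1{t_1}\int_\R\varphi\Big(\frac{t-t_0}{t_1}\Big)e^{-i\tau(t-t_0)}F_1(t,x)\,dt,\\
\mathsf M(t_0)&=\frac1{t_1}\int_\R\Big\la\frac{t-t_0}{t_1}\Big\ra^{-2}\|F_1(t)\|_Z\,dt .
\end{align*}
As $q$ was arbitrary, Step 2 shows that
\[
\big\|\widehat F\big(t_0,\tau+k^{1/2}\Theta(x),x\big)\big\|_{L^2_x}\lesssim k^{-2-\gamma}\mathsf M(t_0)+N^C\nu .
\]
Square this and integrate over $|\tau-\tau_*|\le\varrho+d$. For fixed $(t_0,x)$ the shift $k^{1/2}\Theta(x)$ is at most $d/4$, so the left side controls the integral of the unshifted $|\widehat F|^2$ over $|\tau-\tau_*|\le\varrho+d/2$. Then integrate in $t_0$ over a period. By Parseval's identity the result is $\gtrsim t_1^{-1}\|\Pi_\varrho F\|^2_{L^2\cH^0}$. Since $t_1k^{1/2}=k^\gamma$ and $\|\mathsf M\|_{L^2}\lesssim\|F_1\|_{L^2Z}$, we conclude that
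\begin{equation}\label{step3}
k^2\|\Pi_\varrho F\|_{L^2\cH^0}\lesssim k^{-\gamma/2}\|\Pi_{\varrho+3d}F\|_{L^2Z}+N^C\nu .
\end{equation}

\textbf{Step 4. Iteration.}
Together, \eqref{step1} and \eqref{step3} give
\[
\|\Pi_\varrho F\|_{L^2Z}\lesssim k^{-\gamma/2}\|\Pi_{\varrho+4d}F\|_{L^2Z}+N^C\nu .
\]
Start from $\varrho=d$ and use this $n$ times. As $k^{-n\gamma/2}\le k^{-r}$, we get $\|\Pi_dF\|_{L^2\cH^2}\lesssim N^C\nu$. The same holds near $-\tau_*$, because $F$ is real. The rest of $F$ contributes to $[L,\one_{|D_t|\le\tau_*}]F$ only through frequency shifts of at least $d$. Finally, the constants which depend on $r$ are absorbed by one more power of $N$. \qed

\section{Construction of the standing waves}

\subsection{Settings}
We return to the time $t\in\T$ and work with real functions which are even in $t$. Let $\Pi^N=\one_{|D_t|\le N}$. We put $u=\eps p$ and take $U=(\lambda,p)$ as unknown, with norms $|U|_j=|\lambda|+\|p\|_{C^j(\T;\cU)}$. We solve
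\[
\cR(U)=(\cR_1,\cR_2):=\Big(p+\lambda\cI_\eps,\ \ \eps^{-2}\cT(\eps p)-\frac\pi2\Big)=0,\qquad\cI_\eps=\eps^{-1}\cI(\eps p).
\]
The map $\cR$ is smooth in $(\eps,b,U)$ up to $\eps=0$. At $\eps=0$ it vanishes at
\[
U_0(b)=\big(\om_m^2,\ \om_m^2\La e_m\cos t\big),
\]
for which $S_0p=e_m\cos t$ and $\cI_0=-\La e_m\cos t$.

Let $\fh$ be the Hilbert space of pairs $(\dot\lambda,F)$ with norm given by $\dot\lambda^2+\int_\T(\la\La F_t,F_t\ra+\la K_*F,F\ra)dt$, the forms being taken at $b_0$. In view of Lemma \ref{lin}, we consider the symmetric operator
\[
\fB(\dot\lambda,F)=\Big(-\int_\T\la\cI_\eps,F\ra dt,\ \ \cL F-\dot\lambda\,\cI_\eps\Big).
\]
It is a bounded form on $\fh$, and we identify it with an operator on $\fh$. It depends smoothly on $(\eps,b,U)$ for the norm $|U|_2$. Let $\fB_N$ be its compression to the pairs with $F=\Pi^{N/2}F$.

Let $a$ be a large multiple of $3$, and let $r=2a/3$. In this section the exponents $C$ do not depend on $a$. The amplitude $\eps$ is small, and $N$ is large, in terms of $a$.

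\subsection{One step of the iteration}

\begin{proposition}\label{newton}
Let $M=N^{5/6}$. Assume that $p=\Pi^Mp$, that $\lambda$ is close to $\om_m^2$, and that
\[
|U-U_0|_{r+2}\le1,\qquad|\cR(U)|_0\le M^{-a},\qquad\|\fB_N^{-1}\|\le2N^2 .
\]
Then there is $\dot U=(\dot\lambda,\dot p)$, with $\dot p=\Pi^N\dot p$, such that
\[
|\dot U|_0\le N^CM^{-a},\qquad|\cR(U+\dot U)|_0\le N^{-a}.
\]
It is given by a smooth function of $(\eps,b,U)$, whose first two derivatives are bounded by $N^C$ in the norms $|\cdot|_2$.
\end{proposition}

\begin{proof}
Define $\dot\lambda$, $F$ and $\dot U$ by
\[
\fB_N(\dot\lambda,F)=(-\cR_2,\Pi^{N/2}\cR_1),\qquad q=\cR_1+\dot\lambda\,\cI_\eps,\qquad\dot p_1=-\cN^{-1}(q+\cM F),\qquad\dot p=\Pi^N\dot p_1 .
\]
The bounds on $\dot U$ and its derivatives follow from Lemma \ref{static} and Bernstein's inequality. It remains to estimate the new residual. Call a quantity \emph{small} if it is $O(N^{C-r/3}M^{-a}+N^CM^{-2a})$, and \emph{negligible} if it is $O(N^{-3a})$.

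The $j$-th time derivatives of $\cR_1$, $\cI_\eps$, $\ell$ and of all the coefficients of our operators are $O(M^j)$. Since $M=N^{5/6}$, their frequencies above $cN$ are negligible for each fixed $c>0$. Likewise, by non-stationary phase and up to negligible errors, the change of time \eqref{time} sends frequencies below $cN$ to frequencies below $2\om cN$, and frequencies above $cN$ to frequencies above $\om cN/2$. The corresponding statement holds for its inverse.

\textbf{Step 1. The truncation error is small.}
We have $\Pi^{N/2}(\cL F-q)=0$, and $q$ has frequencies below $N/200$ up to a negligible error. So, in the time $\tilde t$, the function $LF=\ell^3\cL F$ is negligible at frequencies between $\om N/100$ and $\om N/4$. Its part below this range is $\ell^3q$, up to a negligible error.

Apply Proposition \ref{barrier} with $\om N/32$ in place of $N$, and let $F^\flat=\one_{|D_{\tilde t}|\le\tau_*}F$. This function is even, and $\cL F^\flat-q$ is small in $L^2\cH^{-2}$. Up to negligible errors, $F^\flat=\Pi^{N/2}F^\flat$ and $\int\la\cI_\eps,F-F^\flat\ra dt=0$. Hence $\fB_N(0,F-\Pi^{N/2}F^\flat)$ is small. By the bound on $\fB_N^{-1}$, the difference $F-F^\flat$ is small, and therefore $\cL F-q$ is small in $L^2\cH^{-2}$.

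\textbf{Step 2. Return to the strong norm.}
Let $F_1=S_u\dot p_1$. By \eqref{N} and the definition of $\dot p_1$,
\[
\cK(F_1-F)=(\cL F-q)-\zeta\cF_s,\qquad\dd_u\cF\,\dot p_1+q=\cM(F_1-F).
\]
The term $\zeta\cF_s$ is small, being bilinear in $\dot p_1$ and $\cF=\eps\cR_1$. So $F_1-F$ is small in $L^2\cH^2$. Its frequencies above $N$ are negligible, and hence it is small in $C^2(\T;\cH^2)$. The second identity now shows that $\cR_1+\dd\cR_1(\dot\lambda,\dot p_1)$ is small in $C(\T;\cU)$. Moreover $\cR_2+\dd\cR_2\,\dot p_1=-\int\la\cI_\eps,F_1-F\ra dt$ is small.

The difference $\dot p-\dot p_1$ is negligible in $C^2(\T;\cU)$, and the Taylor remainder of $\cR$ is $O(|\dot U|_2^2)$. Thus $|\cR(U+\dot U)|_0\lesssim N^{C-19a/18}+N^{C-5a/3}$, which is at most $N^{-a}$ when $a$ is large.
\end{proof}

\subsection{The excluded parameters}

\begin{lemma}\label{measure}
There are an open interval $J\ni b_0$ and $c_1>0$ with the following property. Let $0<\eps\le c_1$, and let $b\mapsto U(b)$ be $C^1$ with $|U-U_0|_2+|\pa_b(U-U_0)|_2\le c_1$ on $J$. Then, for large $N$,
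\[
\big|\{b\in J:\|\fB_N(\eps,b,U(b))^{-1}\|>N^2\}\big|\lesssim N^{-1/3},
\]
where the norm is infinite if the inverse does not exist.
\end{lemma}

\begin{proof}
Reversing $b$ if necessary, we assume that $d\om_m/db>0$. Let $\fB^0(b)=\fB(0,b,U_0(b))$. We claim that, for some $c,C_2>0$,
\begin{equation}\label{mono}
\pa_b\fB^0\ge4c-C_2(\fB^0)^2\qquad\text{at }b=b_0 .
\end{equation}
Otherwise there are unit vectors $\mathsf v_n=(\dot\lambda_n,F_n)$ with $\fB^0\mathsf v_n\to0$ and $\limsup\,(\pa_b\fB^0\mathsf v_n,\mathsf v_n)_\fh\le0$. On $e_j\cos lt$ the operator $\fB^0$ acts by the factor $(l^2\om_m^2-\om_j^2)/(l^2+\om_j^2)$. The exception is $(j,l)=(m,1)$, which together with $\dot\lambda$ forms an invertible $2\times2$ block. By \eqref{hyp}, $\dot\lambda_n\to0$ and, for each fixed $j$, the component of $F_n$ along $e_j$ tends to $0$ in $\fh$.

The form $\pa_b\La$ is bounded on $\cH^0$ by Lemma \ref{Rlemma}(2), and $\pa_bK_*$ is bounded on $\cH^{7/4}$. They are compact relative to $\La$ and $K_*$, so their contributions tend to $0$. Thus
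\[
(\pa_b\fB^0\mathsf v_n,\mathsf v_n)_\fh=\frac{d\om_m^2}{db}\int_\T\la\La\pa_tF_n,\pa_tF_n\ra dt+o(1).
\]
On the other hand, $(\fB^0\mathsf v_n,\mathsf v_n)_\fh\to0$ forces the last integral to tend to $(1+\om_m^2)^{-1}$. This contradiction proves \eqref{mono}.

Since $\fB^0$ commutes with $\Pi^{N/2}$, inequality \eqref{mono} passes to its compressions. If $J$ and $c_1$ are small, it follows that $\fB_N(b)=\fB_N(\eps,b,U(b))$ satisfies $\pa_b\fB_N\ge3c-C_2\fB_N^2$ on $J$, for all $N$. So, for small $b'-b>0$,
\[
\fB_N(b')\ge\fB_N(b)+(b'-b)\big(2c-C_2\fB_N(b)^2\big).
\]
The right side is an increasing function of $\fB_N(b)$. Hence the min-max values of $\fB_N$, counted from the top, obey the same inequality. Each of them therefore increases at rate at least $c$ while it is in a fixed neighborhood of $0$, and lies in $[-N^{-2},N^{-2}]$ only on a set of measure $O(N^{-2})$.

Finally, $\fB_N\le-c'<0$ on the pairs $(0,F)$ in which $F$ has only space frequencies above a large multiple of $N^{2/3}$. This subspace has codimension $O(N^{5/3})$. So the spectrum above $-c'$ consists of $O(N^{5/3})$ eigenvalues, and the lemma follows.
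\end{proof}

\subsection{The iteration scheme}
Let $\eps_0$ be small, and let the parameter $\bb=(\eps/\eps_0,b)$ range over $\mathcal O_0=[\frac12,1]\times\overline J$. There $|\cR(U_0)|_0\le C_0\eps_0$. Define
\[
N_0=(C_0\eps_0)^{-1/a},\qquad N_n=N_{n-1}^{6/5}.
\]
We construct closed sets $\mathcal O_n\subset\mathcal O_{n-1}$ and $C^2$ maps $\bb\mapsto U_n$ on $\mathcal O_0$, with $p_n=\Pi^{N_n}p_n$, such that for $n\ge1$:
\begin{itemize}
\item[(i)] $|\cR(U_n)|_0\le N_n^{-a}$ on the $N_n^{-3}$-neighborhood of $\mathcal O_n$;
\item[(ii)] $|U_n-U_{n-1}|_0\le N_n^{C-5a/6}$ and $|\pa_\bb^2U_n|_2\le N_n^{C_3}$, where $C_3$ does not depend on $a$;
\item[(iii)] $|U_n-U_{n-1}|_{r+2}+|\pa_\bb(U_n-U_{n-1})|_2\le N_n^{-1}$.
\end{itemize}
Note that (i) holds for $n=0$. Given $U_{n-1}$, put
\[
\mathcal O_n=\big\{\bb\in\mathcal O_{n-1}:\|\fB_{N_n}(\bb,U_{n-1}(\bb))^{-1}\|\le N_n^2\big\}.
\]
By (iii), $\fB(\bb,U_{n-1}(\bb))$ is Lipschitz in $\bb$, uniformly in $n$. So the inverse is bounded by $2N_n^2$ on the $2N_n^{-3}$-neighborhood of $\mathcal O_n$, where (i) also holds at the step $n-1$. On this neighborhood Proposition \ref{newton} provides a correction $\dot U_n$. Let $\chi_n$ be a cutoff supported in it, equal to $1$ on the $N_n^{-3}$-neighborhood, with $|\pa_\bb^j\chi_n|\lesssim N_n^{3j}$. We set $U_n=U_{n-1}+\chi_n\dot U_n$.

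Then (i) and the first half of (ii) hold. The chain rule gives $|\pa_\bb^2U_n|_2\le N_n^C(1+N_{n-1}^{C_3})$, which is at most $N_n^{C_3}$ if $C_3=6C+6$. By Bernstein's inequality, $|U_n-U_{n-1}|_{r+2}\le N_n^{C-a/6}$. Interpolating in $\bb$ between the two bounds of (ii) gives $|\pa_\bb(U_n-U_{n-1})|_2\le N_n^{C+C_3/2-5a/12}$. Thus (iii) holds when $a$ is large, and the induction is complete.

The sequence converges in the norm $|\cdot|_{r+2}$. Its limit $U$ solves $\cR(U)=0$ for $\bb\in\mathcal O_\infty=\bigcap\mathcal O_n$. Given an integer $r_0$, we take $a$ so large that (ii) implies
\begin{equation}\label{close}
|U-U_0|_{r_0}\lesssim N_1^{C+r_0}N_0^{-a}\lesssim\eps_0^{1/2}.
\end{equation}
By (iii), Lemma \ref{measure} applies to each $U_{n-1}$ at each fixed $\eps$. Hence
\[
|\mathcal O_0\setminus\mathcal O_\infty|\lesssim\sum_{n\ge1}N_n^{-1/3}\lesssim\eps_0^{2/(5a)} .
\]

\subsection{Back to the Euler equation}

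\begin{proof}[Proof of Theorem \ref{main}]
Let $\bb\in\mathcal O_\infty$, $u=\eps p$ and $\om=\sqrt\lambda$. Take the surface $z(\om t)$ and the velocity $\om v(\om t)$. The kinematic conditions and Young's law hold by construction. Define the pressure as $-\lambda(\phi_t+\frac12|v|^2)$, minus $g$ times the height, plus a function of time. Then Euler's equation holds in $\Om_t$. Both $v$ and $\phi_t$ belong to $W^{1,p_0}\subset C^\alpha(\overline{\Om_t})$. By \eqref{eq}, the function of time can be chosen so that $\mathsf P=\kappa$ on $\G_t$.

The equation $\cR_2=0$ gives the mean kinetic energy. The regularity and the expansions follow from \eqref{close} and Lemma \ref{coord}, with $r_0$ equal to the order of differentiability asked for in $(\mathrm S_m)$. The first harmonic does not vanish, so the period is minimal.

Finally, take $\eps_0=2^{-i}$ for all large $i$. By Fubini's theorem and Chebyshev's inequality, the set of $b\in J$ for which the excluded amplitudes fill a proportion larger than $2^{-i/(5a)}$ of $[2^{-i-1},2^{-i}]$ has measure $O(2^{-i/(5a)})$. By the Borel--Cantelli lemma, for almost every $b$ the remaining amplitudes have density one at zero. We intersect these sets of $b$ over $r_0$.
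\end{proof}

\begin{proof}[Proof of Corollary \ref{flat}]
We take $b=g$. The operator $\La$ does not depend on $g$, and $\la\pa_gK_*F,F\ra=\|F\|_1^2$. By analytic perturbation theory \cite[Chapter VII]{Kato}, the eigenvalues of $K_*$ relative to $\La$ form analytic branches $\lambda_j(g)$, $g\in\R$. Their derivatives are $\|e_j\|_1^2\ge c>0$. So the second condition in \eqref{hyp} holds at every simple eigenvalue, and each branch has a zero.

Suppose that $\lambda_j\equiv l^2\lambda_m$ for two different branches. At their common zero, the kernel of $K_*$ has dimension at least two. It then contains some $F\ne0$ for which $\eta=F'$ vanishes at $0$. This function satisfies
\[
-\eta''+g\eta=\mathrm{const},\qquad\eta(0)=0,\qquad\eta'(0)=\beta_0\eta(0)=0,\qquad\int_0^1\eta=0 .
\]
By the first three conditions, $\eta$ is a multiple of $\cosh(\sqrt gx)-1$, of $x^2$ or of $1-\cos(\sqrt{-g}x)$, according to the sign of $g$. It does not change sign, which contradicts the fourth condition. Hence \eqref{hyp} holds for all $m$, outside a countable set of stable values of $g$. For each $m$, the other stable values are covered by countably many of the intervals $J$ of Theorem \ref{main}.
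\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
The argument is of the type used in \cite{Uhl}. Deforming $\Sigma$ changes neither $\G_*$ nor $K_*$. By Hadamard's formula, an outward normal displacement $\nu$ changes $\la\La F,G\ra$ at first order by $-\int_\Sigma\nu\,\pa_\bn\psi_F\,\pa_\bn\psi_G$. By unique continuation, the restriction of $\pa_\bn\psi_F$ to any subarc of $\Sigma$ determines $F$. Consequently, if $e,\tilde e$ are orthonormal modes, then $|\pa_\bn\psi_e|$ and $|\pa_\bn\psi_{\tilde e}|$ do not agree on $\Sigma$. So some $\nu$ gives them different relative changes of frequency at first order.

It follows that a small deformation lowers the multiplicity of $\om_m$ if $\om_m$ is multiple. If $\om_m$ is simple and $l\om_m$ is a frequency for some $l\ge2$, a small deformation lowers the multiplicity of $l\om_m$. After finitely many steps we see that, for each $l\ge1$, the condition ``$\om_j\neq l\om_m$ for all $j\ne m$'' holds on a dense set of deformations supported in a fixed closed subarc of $\Sigma$. This set is also open. By Baire's theorem, the first condition in \eqref{hyp} holds for a dense set of walls. Starting from such a wall, displace it by $b\nu$, with $\nu\ge0$ and $\nu\not\equiv0$. Then $d\om_m/db>0$, and Theorem \ref{main} gives $(\mathrm S_m)$ for almost every small $b$.
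\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} T. Alazard and P. Baldi, Gravity capillary standing water waves, \emph{Arch. Ration. Mech. Anal.} \textbf{217} (2015), 741--830.

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus and R. Montalto, Time quasi-periodic gravity water waves in finite depth, \emph{Invent. Math.} \textbf{214} (2018), 739--911.

\bibitem{BB} M. Berti and P. Bolle, Quasi-periodic solutions with Sobolev regularity of NLS on $\T^d$ with a multiplicative potential, \emph{J. Eur. Math. Soc.} \textbf{15} (2013), 229--286.

\bibitem{BM} M. Berti and R. Montalto, Quasi-periodic standing wave solutions of gravity-capillary water waves, \emph{Mem. Amer. Math. Soc.} \textbf{263} (2020).

\bibitem{Bou} J. Bourgain, Construction of periodic solutions of nonlinear wave equations in higher dimension, \emph{Geom. Funct. Anal.} \textbf{5} (1995), 629--639.

\bibitem{CW} W. Craig and C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} \textbf{46} (1993), 1409--1498.

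\bibitem{FT} O. M. Faltinsen and A. N. Timokha, \emph{Sloshing}, Cambridge University Press, 2009.

\bibitem{Gri} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

\bibitem{GT} Y. Guo and I. Tice, Stability of contact lines in fluids: 2D Stokes flow, \emph{Arch. Ration. Mech. Anal.} \textbf{227} (2018), 767--854.

\bibitem{How} J. S. Howland, Floquet operators with singular spectrum. I, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} \textbf{50} (1989), 309--323.

\bibitem{HLW} J. Huang, S. Li and C. Wang, Local well-posedness for compressible capillary-gravity water waves with acute contact angles, arXiv:2608.16007.

\bibitem{HMW} R. Hunt, B. Muckenhoupt and R. Wheeden, Weighted norm inequalities for the conjugate function and Hilbert transform, \emph{Trans. Amer. Math. Soc.} \textbf{176} (1973), 227--251.

\bibitem{IPT} G. Iooss, P. I. Plotnikov and J. F. Toland, Standing waves on an infinitely deep perfect fluid under gravity, \emph{Arch. Ration. Mech. Anal.} \textbf{177} (2005), 367--478.

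\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{KK} N. D. Kopachevsky and S. G. Krein, \emph{Operator approach to linear problems of hydrodynamics}, Vol. 1, Birkh\"auser, 2001.

\bibitem{Lan} D. Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} \textbf{18} (2005), 605--654.

\bibitem{LPPS} M. Levitin, L. Parnovski, I. Polterovich and D. A. Sher, Sloshing, Steklov and corners: asymptotics of sloshing eigenvalues, \emph{J. Anal. Math.} \textbf{146} (2022), 65--125.

\bibitem{MW1} M. Ming and C. Wang, Water waves problem with surface tension in a corner domain I: a priori estimates with constrained contact angle, \emph{SIAM J. Math. Anal.} \textbf{52} (2020); arXiv:1709.00180.

\bibitem{MW2} M. Ming and C. Wang, Water waves problem with surface tension in a corner domain II: the local well-posedness, \emph{Comm. Pure Appl. Math.} \textbf{74} (2021); arXiv:1812.09911.

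\bibitem{MW3} M. Ming and C. Wang, Local well-posedness of the capillary-gravity water waves with acute contact angles, \emph{Arch. Ration. Mech. Anal.} \textbf{248} (2024); arXiv:2112.14001.

\bibitem{Moi} N. N. Moiseev, On the theory of nonlinear vibrations of a liquid of finite volume, \emph{J. Appl. Math. Mech.} \textbf{22} (1958), 860--872.

\bibitem{Nen} G. Nenciu, Adiabatic theory: stability of systems with increasing gaps, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} \textbf{67} (1997), 411--424.

\bibitem{PT} P. I. Plotnikov and J. F. Toland, Nash--Moser theory for standing water waves, \emph{Arch. Ration. Mech. Anal.} \textbf{159} (2001), 1--83.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Poy} T. de Poyferr\'e, A priori estimates for water waves with emerging bottom, \emph{Arch. Ration. Mech. Anal.} \textbf{232} (2019), 763--812.

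\bibitem{RE} W. Ren and W. E, Boundary conditions for the moving contact line problem, \emph{Phys. Fluids} \textbf{19} (2007), 022101.

\bibitem{SZ} J. Shatah and C. Zeng, Local well-posedness for fluid interface problems, \emph{Arch. Ration. Mech. Anal.} \textbf{199} (2011), 653--705.

\bibitem{Sn} I. Ya. \v Sne\u\i berg, Spectral properties of linear operators in interpolation families of Banach spaces, \emph{Mat. Issled.} \textbf{9} (1974), 214--229.

\bibitem{Uhl} K. Uhlenbeck, Generic properties of eigenfunctions, \emph{Amer. J. Math.} \textbf{98} (1976), 1059--1078.

\end{thebibliography}
\end{document}
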